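\documentclass[12pt,a4paper]{article}

\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Uniqueness of positive solutions for Lane--Emden equations with integer exponents in symmetric convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1979, B. Gidas, W.-M. Ni and L. Nirenberg [Comm. Math. Phys. 68 (1979) 209--243] showed that the problem
\[
-\Delta u=u^p,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
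\]
has at most one solution when $\Omega\subset\R^N$ is a ball and $p>1$. In 1988, E.N. Dancer [J. Differential Equations 74 (1988) 120--156] obtained the same conclusion for planar convex domains with two orthogonal axes of symmetry. Uniqueness is conjectured for every bounded convex domain. For $N\ge3$ the known results beyond the ball are perturbative, even under symmetry assumptions. We prove the conjecture for every integer $p\ge2$ and every centrally symmetric convex domain, and more generally for every convex domain whose isometries fix only one point. This settles, for instance, the cubic equation in all boxes, ellipsoids and regular polyhedra of $\R^3$. The result also holds for $-\Delta+\lambda$ with $\lambda\ge0$, for its spectral powers of order greater than $1/2$, and for Lane--Emden systems.
\end{abstract}

\newpage
\tableofcontents

\section{Introduction and overview of the main results}

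We study the Dirichlet problem
\begin{equation}\label{P}
\left\{
\begin{aligned}
&-\Delta u+\lambda u=u^p\quad\text{in }\Omega,\\
&u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain, $p>1$ and $\lambda\ge0$. For $\lambda=0$ this is the Lane--Emden problem. Its solutions include the extremals of the embedding $H^1_0(\Omega)\subset L^{p+1}(\Omega)$, and they describe the extinction profiles of fast diffusion. For $\lambda>0$ the solutions give standing waves of the nonlinear Schr\"odinger equation. If $(N-2)p<N+2$, minimization produces a solution, called a \emph{least energy solution}.

The number of solutions depends on the shape of $\Omega$. A ball carries at most one \cite{GNN,Kwong}, while a dumbbell can carry several \cite{Dancer}. The proofs for the ball reduce \eqref{P} to an ordinary differential equation. For other domains and $\lambda=0$, the main results known to us are the following.
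\begin{itemize}
\item For $N=2$, uniqueness holds in domains that are symmetric and convex with respect to two orthogonal directions \cite{Dancer,DGP}. In planar convex domains the least energy solution is unique \cite{Lin}, and so is the positive solution when $p$ is large \cite{DGIP}.
\item For $N\ge3$, uniqueness holds in perturbative regimes: for $p$ close to $1$ \cite{Lin,DGP}, for $\Omega$ close to a ball \cite{Zou}, and for $p$ close to $\frac{N+2}{N-2}$ in domains that are symmetric and convex with respect to $N$ orthogonal directions \cite{Grossi}.
\end{itemize}
A computer-assisted proof for the square, with $p=2$ and $\lambda\le0$, is given in \cite{MPPR}. These works address a long-standing open problem (see \cite{Kawohl,Dancer,DGP,DGIP}):
\begin{itemize}
\item to show that \eqref{P} has at most one solution whenever $\Omega$ is convex.
\end{itemize}

We solve this problem for integer exponents, in the class of domains given by the following hypotheses.
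\begin{itemize}
\item[$(\Omega_1)$] $\Omega\subset\R^N$ is open, bounded, convex and nonempty.
\item[$(\Omega_2)$] The origin is the only vector fixed by every element of the group $\mathcal O=\{R\in O(N):R\Omega=\Omega\}$.
\end{itemize}
The basic example of $(\Omega_2)$ is $\Omega=-\Omega$. The condition also holds for regular simplices, and for any domain with $N$ hyperplanes of symmetry through the origin whose normals are linearly independent. No smoothness of $\partial\Omega$ is needed.

\begin{theorem}\label{thm1}
Let $N\ge1$ and assume $(\Omega_1)$--$(\Omega_2)$. Let $\lambda\ge0$ and let $p\ge2$ be an integer. Then \eqref{P} has at most one solution in $C^2(\Omega)\cap C(\overline\Omega)$. In particular, it has exactly one if $(N-2)p<N+2$.
\end{theorem}

\begin{remark}
The subcritical cases are all integers $p\ge2$ for $N\le2$, the exponents $p=2,3,4$ for $N=3$, and $p=2$ for $N=4,5$. Nothing is assumed about the energy, the Morse index or the symmetry of the solution. Its invariance under $\mathcal O$ is a consequence of the theorem, also when $\mathcal O$ contains no reflection and moving planes do not apply.
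\end{remark}

Theorem \ref{thm1} is a special case of a result for systems. Let $k_t(x,y)$ be the Dirichlet heat kernel of $\Omega$. For $\alpha>0$, the inverse of the spectral power $(-\Delta+\lambda)^\alpha$ is
\begin{equation}\label{green}
Gf(x)=\frac1{\Gamma(\alpha)}\int_0^\infty\!\!\int_\Omega t^{\alpha-1}e^{-\lambda t}k_t(x,y)f(y)\,dy\,dt .
\end{equation}
By a positive solution of
\begin{equation}\label{S}
(-\Delta+\lambda)^\alpha u=v^p,\qquad(-\Delta+\lambda)^\alpha v=u^q\qquad\text{in }\Omega
\end{equation}
we mean a pair of bounded positive functions with $u=G(v^p)$ and $v=G(u^q)$.

\begin{theorem}\label{thm2}
Let $N\ge1$ and assume $(\Omega_1)$--$(\Omega_2)$. Let $\lambda\ge0$, $\alpha>\frac12$, and let $p,q\ge1$ be integers with $pq>1$. Then \eqref{S} has at most one positive solution.
\end{theorem}

For $\alpha=1$ and $\lambda=0$, \eqref{S} is the Lane--Emden system, whose radial solutions in a ball were shown to be unique in \cite{Dalmasso}. Theorem \ref{thm2} also covers the scalar equation for the spectral fractional Laplacian with $\alpha>\frac12$, and for polyharmonic operators with Navier conditions. To our knowledge, Theorem \ref{thm1} is new already for $-\Delta u=u^3$ in the cube of $\R^3$.

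We do not prove the full conjecture. Non-integer exponents and convex domains that violate $(\Omega_2)$ are not covered, and we make no claim about non-degeneracy.

\bigskip

{\bf Sketch of Main Ideas.}
Our proof loosely resembles the argument of Li and Song \cite{LS} for fractional Schr\"odinger equations, which builds on \cite{FL,FLS}. They test a hypothetical element of the linearized kernel against the identities generated by dilation and by multiplication, and they reach a contradiction from the monotonicity of a scalar quotient $H_{f,\lambda}$. The oscillation theorem of \cite{FS} turns this monotonicity into a sign, so the argument is tied to radial functions.

We also play a dilation relation against a monotone function. We use the heat kernel representation \eqref{green}, which serves in \cite{LS} for a priori bounds. Our proof consists of the following three steps.

First, iterating \eqref{green} turns a solution into a probability measure on an infinite tree with degrees $p+1$ and $q+1$. Each vertex carries a point of $\Omega$, and each edge $e$ carries a time $t_e=\exp s_e$. This is a continuous version of the boundary law construction \cite{Zachary}, and it is the only place where $p,q$ must be integers. Each edge can now be dilated separately, and the response to this dilation is $H=-t\,\partial_t\log k_t$.

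Second, we prove that $H$, averaged over the points, is a monotone function of the family $(s_e)$. On finite graphs this comes from the (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}, whose proof we use with a remainder term. The use of a group without fixed vectors in place of evenness follows \cite{CFM,BC}. We pass to the tree by the approximation theorem of Bowen and Elek \cite{Bowen,Elek,BLS}.

Third, we couple the times of two solutions optimally among all invariant couplings. Optimality gives
\[
\E\,(s'-s)(H'-H)\le0 ,
\]
and the monotonicity forces $s=s'$. The competitors are built from diffusions driven by a common noise, as in the uniqueness proof of Funaki and Spohn \cite{FS} for convex gradient models. See \cite{LZ} for interacting diffusions on regular trees. Gaussian mixtures were recently used in a different way in \cite{CW}, for a quadratic system in $\R^N$.

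\bigskip

{\bf Plan of the Paper.}
Section \ref{sec:pre} collects heat kernel estimates and two tools from probability. Section \ref{sec:finite} proves the monotonicity on finite graphs, and Section \ref{sec:tree} transfers it to the tree. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:proof}.

\bigskip

{\bf Notation and Conventions.}
Hypotheses $(\Omega_1)$--$(\Omega_2)$ are assumed throughout. The centroid of $\Omega$ is fixed by $\mathcal O$, so it is the origin, and $0\in\Omega$. We set
\[
d(x)=1-\inf\{r>0:x\in r\Omega\}.
\]
This function is concave on $\Omega$, takes values in $(0,1]$, and is comparable to $\dist(x,\partial\Omega)$. The variables $s\in\R$ and $t>0$ are always related by $t=\exp s$, and likewise when they carry primes or indices. For $X=(x,y)\in\Omega^2$ we write
\[
z=\frac{x-y}{\sqrt{2t}},\qquad
\Theta(s,X)=1+t+|z|^2+\log\frac1{d(x)}+\log\frac1{d(y)} .
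\]
The group $\mathcal O$ acts diagonally on products of copies of $\R^N$. The letters $c,C$ denote positive constants that may change from line to line. They never depend on a graph or on its times.

\section{Preliminaries}\label{sec:pre}

We use freely that log-concavity is preserved by products of densities, by linear images and by convolution, and that Gaussian measures are log-concave \cite{Prekopa,Borell,BL}. By $(\Omega_2)$, the average of any vector over the compact group $\mathcal O$ is zero. Jensen's inequality therefore shows that an $\mathcal O$-invariant convex function is minimal at the origin. Hence
\begin{equation}\label{ray}
\text{$\mathcal O$-invariant convex functions are nondecreasing along rays from $0$.}
\end{equation}

\subsection{Properties of the Dirichlet heat kernel}

Let $g_t(x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$. The kernel $k_t$ is smooth, positive, symmetric and $\mathcal O$-invariant. We write
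\[
k_t(x,y)=e^{-\Phi_t(x,y)}=g_t(x-y)\,e^{-\Psi_t(x,y)},\qquad H(s,X)=t\,\partial_t\Phi_t(X).
\]
If $\omega$ is a standard Brownian bridge in $\R^N$, then
\begin{equation}\label{bridge}
e^{-\Psi_t(x,y)}=\Prob\big((1-r)x+ry+\sqrt{2t}\,\omega(r)\in\Omega\ \text{ for all }r\in[0,1]\big).
\end{equation}
In particular $\Psi_t\ge0$. Moreover, $k_t$ is the decreasing limit, along $m=2^j$, of
\begin{equation}\label{trotter}
k^{(m)}_t(x_0,x_m)=\int_{\Omega^{m-1}}\prod_{i=1}^m g_{t/m}(x_{i-1}-x_i)\,dx_1\cdots dx_{m-1}.
\end{equation}
Comparison with a supporting half-space, and the spectral theorem, give
\begin{equation}\label{upper}
e^{-\Psi_t(x,y)}\le\frac Ct\min\{d(x),d(y)\},\qquad \iint_{\Omega^2}k_t\le|\Omega|e^{-\lambda_1t},
\end{equation}
where $\lambda_1>0$ is the first Dirichlet eigenvalue.

\begin{lemma}\label{lem:heat}
For every $t>0$, the function $\Psi_t$ is convex and $\Phi_t$ is strictly convex on $\Omega^2$. Moreover $X\cdot\nabla\Psi_t(X)\ge0$, and
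\begin{align}
|\nabla\Phi_t(X)|&\le t^{-1/2}|z|+C\big(1+t+X\cdot\nabla\Psi_t(X)\big),\label{grad}\\
|H(s,X)|&\le C\,\Theta(s,X).\label{Hbound}
\end{align}
\end{lemma}

\begin{proof}
{\bf Step 1.} Convexity. The condition in \eqref{bridge} defines a convex set of triples $(x,y,\omega)$. Hence $\Psi_t$ is convex, as in \cite{BL}, and $X\cdot\nabla\Psi_t\ge0$ by \eqref{ray}. Thus $\Phi_t$ is convex too. Since $2\partial_tk=(\Delta_x+\Delta_y)k$, the function $\Phi_t$ is real analytic on $\Omega^2$. If it were affine on a segment, it would be affine on the whole chord of $\Omega^2$ containing that segment. This is impossible, because $\Phi_t\to\infty$ at the boundary by \eqref{upper}.

\smallskip
{\bf Step 2.} Proof of \eqref{grad}. Put $\delta=\min\{d(x),d(y)\}$. The segment $[x,y]$ has distance at least $c\delta$ from $\partial\Omega$. The small ball estimate $\Prob(\sup|\omega|<\varepsilon)\ge ce^{-C/\varepsilon^2}$ and \eqref{bridge} give
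\begin{equation}\label{crude}
\Psi_t(x,y)\le C(1+t/\delta^2).
\end{equation}
For $Y\in\frac12\Omega^2$, convexity and \eqref{crude} yield
\[
Y\cdot\nabla\Psi_t(X)\le\Psi_t(Y)-\Psi_t(X)+X\cdot\nabla\Psi_t(X)\le C(1+t)+X\cdot\nabla\Psi_t(X).
\]
The set $\frac12\Omega^2$ contains a ball about the origin, and the gradient of $|x-y|^2/4t$ has norm $t^{-1/2}|z|$. This proves \eqref{grad}.

\smallskip
{\bf Step 3.} We claim that $\Psi_t\le C\Theta$. Put $h=\min\{1,\sqrt t\}$. If $\delta\ge h/8$, the claim follows from \eqref{crude}. Otherwise set $\delta_j=2^j\delta$ and choose $m\ge1$ with $h/8\le\delta_m<h/4$. Then $m\le\log_2(1/\delta)$. Define
\[
D_0=\{x\},\qquad D_j=(1-2\delta_j)x+\delta_j\Omega\quad(1\le j\le m),
\]
and define $D_j'$ in the same way from $y$. Points of $D_j$ satisfy $d\ge\delta_j$ and lie within $C\delta_j$ of $x$. For $j\ge1$ we have $|D_j|=\delta_j^N|\Omega|$, and \eqref{crude} gives $k_{\delta_j^2}\ge c\delta_j^{-N}$ on $D_{j-1}\times D_j$. The same holds for the sets $D'_j$. The remaining time $\bar t=t-2\sum_{j=1}^m\delta_j^2$ lies in $[t/2,t]$, and \eqref{crude} gives
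\[
k_{\bar t}\ge c\,t^{-N/2}e^{-C(t+|z|^2)}\quad\text{on }D_m\times D'_m .
\]
By the semigroup property, $k_t(x,y)\ge c^{2m+1}t^{-N/2}e^{-C(t+|z|^2)}$. The claim follows.

\smallskip
{\bf Step 4.} Proof of \eqref{Hbound}. Fix $X$ and put $\varrho=t^{-1/2}$. The probability in \eqref{bridge} equals $\Prob(\omega\in\varrho K)$, where $K$ is a convex set of paths that contains $0$ and does not depend on $t$. So $\Psi_t(X)$ is a nonnegative, nonincreasing and convex function of $\varrho$. Comparing its tangent at $\varrho$ with its value at $\varrho/2$, we get
\[
0\le t\,\partial_t\Psi_t=-\tfrac12\varrho\,\partial_\varrho\Psi_t\le\Psi_{4t}\le C\Theta .
\]
Since $H=\frac N2-\frac12|z|^2+t\,\partial_t\Psi_t$, the proof is complete.
\end{proof}

\subsection{A variance estimate}

The next result is used in Section \ref{sec:finite}.

\begin{proposition}[Cordero-Erausquin--Fradelizi--Maurey, \cite{CFM}]\label{prop:CFM}
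Let $\nu=e^{-W}d\zeta$ be a probability measure on a Euclidean space, with $W$ smooth and $D^2W\ge\mathrm{Id}$. If $f\in H^1(\nu)$ and $\int\nabla f\,d\nu=0$, then
\[
\operatorname{Var}_\nu(f)\le\frac12\int|\nabla f|^2d\nu .
\]
\end{proposition}

\subsection{Two diffusions with a common noise}

Let $U$ be either $\R$ or $\Omega$. Call a probability density $\rho$ on $U$ \emph{regular} if it is smooth and positive and, in the case $U=\Omega$, the quotient $\rho/d^2$ is bounded. For such $\rho$, consider
\begin{equation}\label{sde}
dY(r)=\nabla\log\rho(Y(r))\,dr+\sqrt2\,dB(r),
\end{equation}
where $B$ is a Brownian motion independent of $Y(0)$.

If $Y(0)$ has law $\rho$, then the solution stays in $U$ for all times and $Y(r)$ has law $\rho$. Indeed, the diffusion killed on leaving $U$ is symmetric with respect to $\rho$, and its Dirichlet form is the closure of $\int|\nabla f|^2\rho$ on $C_c^\infty(U)$; see \cite{FOT}. The constant $1$ belongs to the form domain and has zero energy. For $U=\R$ this follows from the usual cutoffs. For $U=\Omega$ it follows from the cutoffs $\min\{1,(jd-1)_+\}$, whose energy is at most $C|\{d<2/j\}|$. So the semigroup preserves constants, and by symmetry it preserves $\rho$.

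\begin{lemma}\label{lem:couple}
Let $Y,Y'$ be $U$-valued random variables on one probability space. Suppose that they have regular conditional densities $\rho,\rho'$ given $\sigma$-fields $\mathcal F,\mathcal F'$, respectively. Put $D=\nabla\log\rho(Y)$ and $D'=\nabla\log\rho'(Y')$. Assume that $D,D'\in L^1$ if $U=\Omega$, and that $Y,Y',D,D'\in L^2$ if $U=\R$.

Solve \eqref{sde} for $\rho$ and for $\rho'$, starting from $Y$ and $Y'$, with the same Brownian motion $B$, independent of all these data. Then $Y(r)$ and $Y'(r)$ have conditional densities $\rho$ and $\rho'$ given $\mathcal F$ and $\mathcal F'$, and
\[
\frac{d}{dr}\Big|_{r=0^+}\E|Y(r)-Y'(r)|^2=2\,\E\,(Y-Y')\cdot(D-D').
\]
\end{lemma}

\begin{proof}
The first assertion follows by conditioning. Put $D(r)=\nabla\log\rho(Y(r))$ and define $D'(r)$ likewise. The noise cancels in the difference, so
\[
|Y(\varepsilon)-Y'(\varepsilon)|^2-|Y-Y'|^2=2\int_0^\varepsilon(Y(r)-Y'(r))\cdot(D(r)-D'(r))\,dr .
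\]
The integrand is almost surely continuous in $r$. It is bounded by $C(|D(r)|+|D'(r)|)$ if $U=\Omega$, and by $Y(r)^2+Y'(r)^2+D(r)^2+D'(r)^2$ if $U=\R$. Each term in these bounds is integrable and has a law that does not depend on $r$. Hence the integrand is uniformly integrable, and its expectation is continuous in $r$.
\end{proof}

\section{Monotonicity on finite graphs}\label{sec:finite}

Let $(V,E)$ be a finite graph in which every edge $e$ has two distinct endpoints $a(e),b(e)$. Multiple edges are allowed. For $s\in\R^E$ and $x\in\Omega^V$ we write
\[
X_e=(x_{a(e)},x_{b(e)}),\qquad z_e=\frac{x_{a(e)}-x_{b(e)}}{\sqrt{2t_e}},\qquad H_e=H(s_e,X_e).
\]
We define
\[
\mathcal Z(s)=\int_{\Omega^V}\prod_{e\in E}k_{t_e}(X_e)\,dx,\qquad
\langle F\rangle_s=\frac1{\mathcal Z(s)}\int_{\Omega^V}F\prod_{e\in E}k_{t_e}(X_e)\,dx .
\]
Inside $\langle\cdot\rangle_{s'}$, the quantities $z_e$ and $H_e$ are formed with $s'$.

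\subsection{Uniform a priori bounds}

\begin{lemma}\label{lem:bounds}
For all $w\in V$, $e\in E$, $\delta\in(0,1)$ and $m\ge1$,
\[
\langle\mathbf 1_{\{d(x_w)<\delta\}}\rangle_s\le N\delta,\qquad
\langle|z_e|^m\rangle_s\le C_m,\qquad
\langle\Theta(s_e,X_e)^m\rangle_s\le C_m(1+t_e)^m .
\]
Moreover,
\begin{equation}\label{virial}
\sum_{e\in E}\big\langle X_e\cdot\nabla\Psi_{t_e}(X_e)\big\rangle_s\le N|V| .
\end{equation}
\end{lemma}

\begin{proof}
The density of $x_w$ is log-concave and $\mathcal O$-invariant, so by \eqref{ray} it is nonincreasing along rays. Conditioning on the direction of $x_w$, we see that $1-d(x_w)$ is stochastically smaller than it is under the uniform law on $\Omega$. Thus $d(x_w)<\delta$ has probability at most $1-(1-\delta)^N\le N\delta$.

By Lemma \ref{lem:heat}, the density of $x$ is $e^{-|z_e|^2/2}$ times an $\mathcal O$-invariant log-concave function. By Pr\'ekopa's theorem the density of $z_e$ has the same form. The same argument shows that $|z_e|$ is stochastically smaller than the norm of a standard Gaussian vector. This gives the second bound, and the third follows from the first two.

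Finally, put $W(x)=\sum_e\Phi_{t_e}(X_e)$. Then
\[
x\cdot\nabla W=\sum_e\big(|z_e|^2+X_e\cdot\nabla\Psi_{t_e}(X_e)\big)\ge0,
\]
and $e^{-W}$ vanishes on $\partial(\Omega^V)$ if there are no isolated vertices, which we may assume. Integration by parts on each ray gives $\langle x\cdot\nabla W\rangle_s=N|V|$. This proves \eqref{virial}.
\end{proof}

\subsection{Monotonicity with respect to dilations}

The concavity statement in the next lemma is the (B)-theorem of \cite{CFM}. We also need the lower bound \eqref{Bq}.

\begin{lemma}\label{lem:B}
Let $I$ be a finite set, and let $\mathfrak m$ be a nonzero, finite, compactly supported, $\mathcal O$-invariant log-concave measure on $(\R^N)^I$. Let $A$ be a linear map that acts on each factor $\R^N$ as a real multiple of the identity. For $\theta\in\R$ put
\[
\psi(\theta)=\log\int e^{-|e^{\theta A}y|^2/2}\,\mathfrak m(dy),
\]
and let $\nu_\theta$ be the law of $\zeta=e^{\theta A}y$ under $e^{-\psi(\theta)-|e^{\theta A}y|^2/2}\mathfrak m(dy)$. Then $\psi$ is concave. For every bounded $\mathcal O$-invariant function $\varphi$ with Lipschitz constant $L$,
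\begin{equation}\label{Bq}
\Big(\int\varphi\,d\nu_1-\int\varphi\,d\nu_0\Big)^2\le\frac{L^2}2\big(\psi'(0)-\psi'(1)\big).
\end{equation}
\end{lemma}

\begin{proof}
Convolve $\mathfrak m$ and $\varphi$ with a centered isotropic Gaussian. This preserves invariance, log-concavity and the Lipschitz bound. As the variance tends to zero, $\psi$, $\psi'$ and both integrals in \eqref{Bq} converge. We may therefore assume that $\varphi$ is smooth and that $\mathfrak m$ has a smooth positive density. Then each $\nu_\theta$ is $\mathcal O$-invariant and satisfies the hypotheses of Proposition \ref{prop:CFM}.

If $f$ is $\mathcal O$-invariant, the vector $\int\nabla f\,d\nu_\theta$ is fixed by $\mathcal O$, so it vanishes by $(\Omega_2)$. Hence the bilinear form
\[
\mathcal D_\theta(f_1,f_2)=\frac12\int\nabla f_1\cdot\nabla f_2\,d\nu_\theta-\operatorname{Cov}_{\nu_\theta}(f_1,f_2)
\]
is positive semidefinite on $\mathcal O$-invariant functions in $H^1(\nu_\theta)$.

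The function $f(\zeta)=\zeta\cdot A\zeta$ is $\mathcal O$-invariant. At fixed $y$ we have $\partial_\theta\zeta=\frac12\nabla f(\zeta)$ and $\partial_\theta\frac12|\zeta|^2=f(\zeta)$. Differentiation under the integral gives
\[
\psi'=-\int f\,d\nu_\theta,\qquad \psi''=-\mathcal D_\theta(f,f),\qquad
\frac{d}{d\theta}\int\varphi\,d\nu_\theta=\mathcal D_\theta(f,\varphi).
\]
So $\psi$ is concave. By the Cauchy--Schwarz inequality for $\mathcal D_\theta$,
\[
\mathcal D_\theta(f,\varphi)^2\le\mathcal D_\theta(\varphi,\varphi)\,\mathcal D_\theta(f,f)\le-\tfrac12L^2\psi''(\theta).
\]
Integrating over $[0,1]$ and using Jensen's inequality, we obtain \eqref{Bq}.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $s,s'\in\R^E$, and let $\varphi_e:[0,\infty)\to\R$, $e\in E$, be bounded $1$-Lipschitz functions. Then
\begin{multline}\label{monofinite}
\frac1{|E|}\sum_{e}(s'_e-s_e)\big(\langle H_e\rangle_{s'}-\langle H_e\rangle_s\big)\\
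\ge2\Big(\frac1{|E|}\sum_e\big(\langle\varphi_e(|z_e|)\rangle_{s'}-\langle\varphi_e(|z_e|)\rangle_s\big)\Big)^2 .
\end{multline}
\end{proposition}

\begin{proof}
Put $s(\theta)=s+\theta(s'-s)$ and $\chi(\theta)=\log\mathcal Z(s(\theta))$ for $\theta\in\R$. By \eqref{Hbound} we may differentiate under the integral, and
\[
\chi'(\theta)=-\sum_e(s'_e-s_e)\langle H_e\rangle_{s(\theta)} .
\]
Thus the left side of \eqref{monofinite} equals $(\chi'(0)-\chi'(1))/|E|$.

Define $\chi_m$ and $\langle\cdot\rangle^{(m)}$ in the same way, with the kernel $k^{(m)}$ of \eqref{trotter} in place of $k$. This amounts to dividing each edge $e$ into $m$ pieces, with points
\[
x_{a(e)}=x_{e,0},\ x_{e,1},\ \dots,\ x_{e,m}=x_{b(e)}
\]
in $\Omega$. Let $V_m$ be the vertex set of the subdivided graph. Let $\mathfrak m$ be the image of Lebesgue measure on $\Omega^{V_m}$ under the linear map
\[
y_{e,i}=\frac{x_{e,i-1}-x_{e,i}}{\sqrt{2t_e/m}},\qquad e\in E,\quad1\le i\le m .
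\]
It satisfies the hypotheses of Lemma \ref{lem:B}. Let $A$ multiply $y_{e,i}$ by $-\frac12(s'_e-s_e)$. The logarithms of the prefactors $(4\pi t_e(\theta)/m)^{-N/2}$ are affine in $\theta$. Hence $\chi_m$ differs from the function $\psi$ of that lemma by an affine function.

At the parameter $s(\theta)$ we have $z_e=m^{-1/2}\sum_i\zeta_{e,i}$. The function
\[
\varphi(\zeta)=\sum_e\varphi_e\Big(\Big|m^{-1/2}\sum_{i=1}^m\zeta_{e,i}\Big|\Big)
\]
is bounded, $\mathcal O$-invariant and $|E|^{1/2}$-Lipschitz. By Lemma \ref{lem:B}, $\chi_m$ is concave and
\[
\Big(\sum_e\big(\langle\varphi_e(|z_e|)\rangle^{(m)}_{s'}-\langle\varphi_e(|z_e|)\rangle^{(m)}_s\big)\Big)^2
\le\frac{|E|}2\big(\chi_m'(0)-\chi'_m(1)\big).
\]
Let $m=2^j\to\infty$. By dominated convergence, the averages on the left converge and $\chi_m\to\chi$ pointwise on $\R$. Since the $\chi_m$ are concave and $\chi$ is differentiable, also $\chi_m'\to\chi'$ pointwise. This proves \eqref{monofinite}.
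\end{proof}

\section{Monotonicity on the infinite tree}\label{sec:tree}

Fix integers $p,q\ge1$, and consider the free product
\[
\Lambda=\langle\sigma,\tau\mid\sigma^{q+1}=\tau^{p+1}=1\rangle ,
\]
whose identity element we denote by $o$. A left action of $\Lambda$ on a set $E$ defines a bipartite graph with edge set $E$. Its vertices of the \emph{first kind} are the $\sigma$-orbits, and its vertices of the \emph{second kind} are the $\tau$-orbits. The edge $e$ joins $a(e)=\langle\sigma\rangle e$ to $b(e)=\langle\tau\rangle e$.

For $E=\Lambda$ this graph is the tree $\mathbb T$ in which the two kinds of vertices have degrees $q+1$ and $p+1$. Right multiplications are automorphisms of $\mathbb T$. They preserve the two kinds and act transitively on the edges. A random family indexed by edges and vertices of $\mathbb T$ is called \emph{stationary} if its law is invariant under these automorphisms.

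\subsection{Uniqueness of the equilibrium field}

\begin{definition}\label{def:field}
Let $\ell=(\ell_e)_{e\in\Lambda}$ be a random family with values in $\R$ or $\R^2$, and let $s=(s_e)$ be one of its components. A random family $x=(x_w)$ of points of $\Omega$, indexed by the vertices of $\mathbb T$, is an \emph{equilibrium field for $s$ over $\ell$} if $(\ell,x)$ is stationary and the following conditions hold.
\begin{itemize}
\item[$(E_1)$] For every vertex $w$, the conditional density $\rho_w$ of $x_w$, given $\ell$ and all the other points, is proportional to $\prod_{e\ni w}k_{t_e}(X_e)$.
\item[$(E_2)$] $\E|\nabla\Phi_{t_o}(X_o)|<\infty$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:field}
If $x$ is an equilibrium field for $s$ over $\ell$, then the law of $\ell$ determines the law of $(\ell,x)$.
\end{proposition}

\begin{proof}
Take two such laws with the same marginal for $\ell$. Consider the stationary triples $(\ell,x,\tilde x)$ for which $(\ell,x)$ and $(\ell,\tilde x)$ have these two laws. One such triple is obtained by sampling $x$ and $\tilde x$ independently given $\ell$. The set of their laws is tight and weakly closed. Hence some triple minimizes $\E|X_o-\tilde X_o|^2$, and we fix it.

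Every vertex has degree at least two, so the conditional densities $\rho_w,\tilde\rho_w$ are regular by \eqref{upper}. Attach independent Brownian motions $B_w$ to the vertices $w$ of the first kind. Let $x_w$ and $\tilde x_w$ evolve by \eqref{sde}, with densities $\rho_w$ and $\tilde\rho_w$ and the common noise $B_w$. Keep $\ell$ and the points at vertices of the second kind fixed. The densities depend only on these fixed data.

By $(E_1)$, the evolution at one vertex preserves the laws of $(\ell,x)$ and $(\ell,\tilde x)$. The same then holds for finitely many vertices. It holds for all vertices of the first kind at once, because a law is determined by its finite-dimensional marginals. The evolved triple is stationary, so it is a competitor.

Write $a=a(o)$, and let $\nabla_1,\nabla_2$ be the gradients in the two factors of $\Omega^2$. Minimality, $(E_2)$ and Lemma \ref{lem:couple} give
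\[
\sum_{e\ni a}\E\,(x_a-\tilde x_a)\cdot\big(\nabla_1\Phi_{t_e}(X_e)-\nabla_1\Phi_{t_e}(\tilde X_e)\big)\le0 .
\]
The law of $(t_e,X_e,\tilde X_e)$ does not depend on $e$. So all the terms are equal, and the term with $e=o$ is nonpositive. The same argument for the vertices of the second kind gives the corresponding inequality for $\nabla_2$. Adding the two, we find
\[
\E\,(X_o-\tilde X_o)\cdot\big(\nabla\Phi_{t_o}(X_o)-\nabla\Phi_{t_o}(\tilde X_o)\big)\le0 .
\]
Since $\Phi_t$ is strictly convex, $X_o=\tilde X_o$ almost surely. By stationarity, $x=\tilde x$.
\end{proof}

\subsection{Approximation by finite graphs}

We call a stationary real family $s=(s_e)$ \emph{admissible} if $s_g\ne s_o$ almost surely for every $g\ne o$, and
\begin{equation}\label{adm}
\E\big(s_o^4+t_o^4+t_o^{-\beta}\big)<\infty\quad\text{for some }\beta>\tfrac12 .
\end{equation}
The following lemma is a special case of the approximation theorem for invariant processes on trees \cite{Bowen,Elek,BLS}. We give a proof because we also need the moment bound.

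\begin{lemma}\label{lem:sofic}
Let $\ell=(s,s')$ be stationary, with $s$ and $s'$ admissible. There are finite $\Lambda$-sets $E_n$, on which $\langle\sigma\rangle$ and $\langle\tau\rangle$ act freely, and labels $\ell^n=(s^n,s'^n):E_n\to\R^2$, such that the following holds for a uniformly distributed $e\in E_n$.
\begin{itemize}
\item[(i)] The family $(\ell^n_{ge})_{g\in\Lambda}$ converges in law to $\ell$.
\item[(ii)] The fourth moments of $s^n_e,s'^n_e,t^n_e,t'^n_e$ are bounded in $n$.
\item[(iii)] On each finite subtree of $\mathbb T$, the graph map induced by $g\mapsto ge$ is injective with probability tending to one.
\end{itemize}
\end{lemma}

\begin{proof}
Equip $\Xi=(\R^2)^\Lambda$ with the metric $\dist(\xi,\eta)=\sum_gc_g\min\{1,|\xi_g-\eta_g|\}$, where the $c_g>0$ are summable. The formula $(h\xi)_g=\xi_{gh}$ defines a left action of $\Lambda$ by uniformly continuous maps. It preserves the law $P$ of $\ell$. Take independent samples $\xi^1,\xi^2,\dots$ from $P$ and form the two lists
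\[
(\sigma^i\xi^j)_{0\le i\le q,\ 1\le j\le n(p+1)},\qquad
(\tau^i\xi^j)_{0\le i\le p,\ 1\le j\le n(q+1)} .
\]
They have the same length. Almost surely both empirical measures converge weakly to $P$, and along the first list the empirical fourth moments of $s_o,s'_o,t_o,t'_o$ converge. Fix such a realization.

The metric is bounded, so the Wasserstein distance between the two empirical measures tends to zero. By Birkhoff's theorem on doubly stochastic matrices, this distance is attained by a bijection between the two index sets. Identify the index sets through this bijection and call the result $E_n$. The lists become maps $\xi,\eta:E_n\to\Xi$, and $\dist(\xi(e),\eta(e))\to0$ in probability.

Let $\sigma$ act on $E_n$ by shifting the index $i$ of the first list cyclically. Let $\tau$ do the same for the second list. This defines an action of $\Lambda$ in which both cyclic groups act freely, and
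\[
\xi(\sigma e)=\sigma\xi(e),\qquad\eta(\tau e)=\tau\eta(e).
\]
By induction on the word length, $\dist(\xi(ge),g\xi(e))\to0$ in probability for each $g\in\Lambda$. Put $\ell^n_e=\xi(e)_o$. Then $\ell^n_{ge}-\xi(e)_g\to0$ in probability, which gives (i). Property (ii) holds by the choice of the realization.

If $g\ne o$ and $ge=e$, then $s^n_{ge}=s^n_e$. The set $\{s_g=s_o\}$ is closed and $P$-null, so (i) implies that $\Prob(ge=e)\to0$. Applying this to finitely many $g$, we obtain injectivity on any finite set of edges. Injectivity on all the edges that meet a finite subtree implies injectivity on its vertices. This proves (iii).
\end{proof}

\begin{proposition}\label{prop:tree}
Let $\ell=(s,s')$ be stationary, with $s$ and $s'$ admissible. Let $x$ and $x'$ be equilibrium fields over $\ell$ for $s$ and $s'$, respectively. Form $H_o,z_o$ from $(s_o,X_o)$, and $H'_o,z'_o$ from $(s'_o,X'_o)$. Then
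\begin{equation}\label{monotree}
\E\,(s'_o-s_o)(H'_o-H_o)\ge2\big(\E\,\varphi(\ell_o,|z'_o|)-\E\,\varphi(\ell_o,|z_o|)\big)^2
\end{equation}
for every bounded continuous $\varphi:\R^2\times[0,\infty)\to\R$ that is $1$-Lipschitz in its last variable.
\end{proposition}

\begin{proof}
Let $(V_n,E_n)$ and $\ell^n$ be the labelled graphs of Lemma \ref{lem:sofic}. All degrees are at least two, so $|V_n|\le|E_n|$. Sample a point of $\Omega^{V_n}$ from $\langle\cdot\rangle_{s^n}$ and, independently, a uniform edge $e\in E_n$. Pull the labels and the points back to $\mathbb T$ by $g\mapsto ge$. We obtain a stationary law $P_n$ for the labels and points on $\mathbb T$.

By the first bound of Lemma \ref{lem:bounds}, the laws of the points are tight in the open set $\Omega$. Along a subsequence, $P_n$ therefore converges weakly to the law of a stationary pair $(\ell,\hat x)$. We check that $\hat x$ is an equilibrium field for $s$ over $\ell$.

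Let $F$ be a bounded continuous function of finitely many labels and points. Let $\Pi_wF$ be its integral in the variable $x_w$ against the density in $(E_1)$. Then $\Pi_wF$ is again bounded and continuous, and it depends on finitely many variables. On the finite graph, the conditional density of a point is given by the formula in $(E_1)$. Hence Lemma \ref{lem:sofic}(iii) gives $\int(F-\Pi_wF)\,dP_n\to0$. Passing to the limit, we obtain $(E_1)$.

By Lemma \ref{lem:bounds} and Fatou's lemma, $|\hat z_o|$ has all moments, and the nonnegative variable $\hat X_o\cdot\nabla\Psi_{t_o}(\hat X_o)$ has expectation at most $N$. By \eqref{adm} and H\"older's inequality, $t_o^{-1/2}|\hat z_o|$ is integrable. So $(E_2)$ follows from \eqref{grad}.

Proposition \ref{prop:field} now shows that $(\ell,\hat x)$ has the law of $(\ell,x)$. Thus the whole sequence $P_n$ converges to this law. The function $(s'_o-s_o)H(s_o,X_o)$ is continuous. It is bounded in $L^2(P_n)$, uniformly in $n$, by \eqref{Hbound}, Lemma \ref{lem:bounds} and Lemma \ref{lem:sofic}(ii). Consequently,
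\begin{align*}
\frac1{|E_n|}\sum_e(s'^n_e-s^n_e)\langle H_e\rangle_{s^n}&\longrightarrow\E\,(s'_o-s_o)H_o,\\
\frac1{|E_n|}\sum_e\langle\varphi(\ell^n_e,|z_e|)\rangle_{s^n}&\longrightarrow\E\,\varphi(\ell_o,|z_o|).
\end{align*}
The same argument applies to $\langle\cdot\rangle_{s'^n}$ and $x'$, on the same graphs. We conclude by passing to the limit in Proposition \ref{prop:finite}, with $\varphi_e=\varphi(\ell^n_e,\cdot)$.
\end{proof}

\section{Uniqueness of the positive solution: proof of Theorems \ref{thm1}, \ref{thm2}}\label{sec:proof}

In this section the hypotheses of Theorem \ref{thm2} are in force.

\subsection{Construction of the measure associated with a solution}

Let $(u,v)$ be a positive solution of \eqref{S}, and put
\[
\kappa(s,x,y)=\frac1{\Gamma(\alpha)}\,t^\alpha e^{-\lambda t}k_t(x,y).
\]
Since $ds=dt/t$, the system reads
\begin{equation}\label{fixed}
u(x)=\iint\kappa(s,x,y)v(y)^p\,dy\,ds,\qquad v(y)=\iint\kappa(s,x,y)u(x)^q\,dx\,ds .
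\end{equation}
Put $Z=\int u^{q+1}=\int v^{p+1}$. Let $T$ be a finite subtree of $\mathbb T$ with at least one edge. On the variables $s_e$ and $x_w$ indexed by $T$, consider the density
\begin{equation}\label{density}
\frac1Z\prod_{e\in T}\kappa(s_e,X_e)\prod_{a}u(x_a)^{q+1-\deg_Ta}\prod_{b}v(x_b)^{p+1-\deg_Tb},
\end{equation}
where $a$ and $b$ run over the vertices of $T$ of the first and second kind.

By \eqref{fixed}, integrating out a leaf together with its edge gives the density of the smaller subtree. For a single edge the total mass is one. Kolmogorov's theorem therefore provides a law $\mu$ for $(s,x)$ on $\mathbb T$ with the marginals \eqref{density}. This law is stationary.

\begin{lemma}\label{lem:mu}
The following assertions hold under $\mu$.
\begin{itemize}
\item[(i)] The points $x_{a(o)}$ and $x_{b(o)}$ have densities $u^{q+1}/Z$ and $v^{p+1}/Z$.
\item[(ii)] Given all the other variables, $s_e$ has density proportional to $\kappa(\cdot,X_e)$.
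\item[(iii)] Given $s$, the law of $X_o$ charges every nonempty open subset of $\Omega^2$.
\item[(iv)] The variables $s_o,t_o,H_o$ have all moments, $s$ is admissible, and $x$ is an equilibrium field for $s$ over $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) follows from \eqref{fixed}. For any finite set of variables, the conditional density given the others can be read from \eqref{density}, and it does not depend on $T$ once $T$ is large. This gives (ii) and $(E_1)$. It also shows that $X_o$ has a positive conditional density on $\Omega^2$ given $s$ and the other points, which implies (iii).

Since $u,v$ are bounded, \eqref{upper} shows that every measurable $F\ge0$ satisfies
\[
\E F(s_o,X_o)\le C\int_{\R}t^\alpha e^{-\lambda_1t}\,\langle F(s,\cdot)\rangle_s\,ds ,
\]
where $\langle\cdot\rangle_s$ refers to the graph with one edge. By Lemma \ref{lem:bounds}, the variables $s_o$, $t_o$ and $\Theta(s_o,X_o)$ have all moments, and $X_o\cdot\nabla\Psi_{t_o}(X_o)$ is integrable. By \eqref{Hbound}, $H_o$ has all moments. Moreover, $\E t_o^{-\beta}<\infty$ for $\frac12<\beta<\alpha$. For $g\ne o$ the pair $(s_o,s_g)$ has a density, so $s$ is admissible. Finally, $(E_2)$ follows from \eqref{grad} and H\"older's inequality.
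\end{proof}

\subsection{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $(u_1,v_1)$ and $(u_2,v_2)$ be positive solutions. Let $\mu$ and $\mu'$ be the associated laws of $(s,x)$ and $(s',x')$.

\smallskip
{\bf Step 1.} Choice of a coupling.
The stationary couplings $\ell=(s,s')$ of the two families $s$ and $s'$ form a nonempty weakly compact set. The cost $\E(s_o-s'_o)^2$ is finite and lower semicontinuous on it. Fix a minimizer.

Given $\ell$, sample $x$ from $\mu(\cdot\mid s)$ and, independently, $x'$ from $\mu'(\cdot\mid s')$. The family $(s,x,s',x')$ is a stationary coupling of $\mu$ and $\mu'$. Given $s$, the family $x$ is independent of $s'$. Hence $(E_1)$ remains true when we also condition on $s'$, and $x$ is an equilibrium field for $s$ over $\ell$. Likewise, $x'$ is an equilibrium field for $s'$ over $\ell$. So Proposition \ref{prop:tree} applies.

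\smallskip
{\bf Step 2.} The dilation inequality.
Keep $x$ and $x'$ fixed, and attach independent Brownian motions $B_e$ to the edges. Let $s_e$ and $s'_e$ evolve by \eqref{sde}, with the common noise $B_e$ and with densities proportional to $\kappa(\cdot,X_e)$ and $\kappa(\cdot,X'_e)$.

By Lemma \ref{lem:mu}(ii), the evolution on one edge preserves $\mu$ and $\mu'$. As in the proof of Proposition \ref{prop:field}, so does the evolution on all edges. Thus the evolved pair $(s(r),s'(r))$ is a competitor in Step 1. The drift is
\[
\partial_s\log\kappa=\alpha-\lambda t-H,
\]
which is square integrable by Lemma \ref{lem:mu}(iv). Minimality and Lemma \ref{lem:couple} give
\[
\E\,(s'_o-s_o)\big(-\lambda t'_o-H'_o+\lambda t_o+H_o\big)\ge0 .
\]
Since $\lambda\ge0$ and $t$ is an increasing function of $s$, we obtain
\begin{equation}\label{dil}
\E\,(s'_o-s_o)(H'_o-H_o)\le-\lambda\,\E\,(s'_o-s_o)(t'_o-t_o)\le0 .
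\end{equation}

\smallskip
{\bf Step 3.} The times coincide.
By \eqref{monotree} and \eqref{dil},
\begin{equation}\label{equal}
\E\,\varphi(\ell_o,|z'_o|)=\E\,\varphi(\ell_o,|z_o|)
\end{equation}
for every $\varphi$ allowed in Proposition \ref{prop:tree}. Let $M$ be the diameter of $\Omega$, and choose
\[
\varphi(s,s',r)=\min\big\{1,\big(r-M/\sqrt{2t}\,\big)_+\big\}.
\]
The right side of \eqref{equal} vanishes, because $|z_o|\le M/\sqrt{2t_o}$. Hence the left side vanishes too, which means that
\[
|x'_{a(o)}-x'_{b(o)}|\le M\sqrt{t'_o/t_o}\qquad\text{almost surely}.
\]
By Lemma \ref{lem:mu}(iii) and the construction in Step 1, the conditional essential supremum of the left side, given $\ell$, equals $M$. Therefore $t'_o\ge t_o$ almost surely. Replacing $t$ by $t'$ in the definition of $\varphi$ gives the opposite inequality. By stationarity, $s=s'$ almost surely.

\smallskip
{\bf Step 4.} The solutions coincide.
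The families $s$ and $s'$ have the same law. By Lemma \ref{lem:mu}(iv) and Proposition \ref{prop:field}, it follows that $\mu=\mu'$. By Lemma \ref{lem:mu}(i), there are constants $c_1,c_2>0$ with $u_2=c_1u_1$ and $v_2=c_2v_1$ almost everywhere. The equations give $c_1=c_2^p$ and $c_2=c_1^q$. Since $pq>1$, we get $c_1=c_2=1$. By \eqref{fixed}, the two solutions agree everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ solve \eqref{P}, and take $\alpha=1$ in \eqref{green}. Every boundary point of a convex domain is regular, so $G(u^p)$ is continuous up to $\partial\Omega$ and vanishes there. By the maximum principle, $u=G(u^p)$. Thus $(u,u)$ is a positive solution of \eqref{S} with $q=p$, and uniqueness follows from Theorem \ref{thm2}.

If $(N-2)p<N+2$, the embedding $H^1_0(\Omega)\subset L^{p+1}(\Omega)$ is compact. So $\int(|\nabla u|^2+\lambda u^2)$ has a nonnegative minimizer under the constraint $\|u\|_{L^{p+1}}=1$. By standard elliptic regularity and the strong maximum principle, a multiple of this minimizer solves \eqref{P}.
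\end{proof}

\end{document}
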